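# Lebesgue spectrum for time-changes of unipotent flows, and the critical Hölder exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every time-change of an ergodic unipotent flow on a finite-volume quotient of a semisimple Lie group has countable Lebesgue spectrum, provided its generator is square integrable and Hölder of exponent greater than 1/2. This establishes the Katok–Thouvenot conjecture, previously known for smooth time-changes on compact hyperbolic surfaces, for all such flows. The threshold 1/2 is sharp: on every compact hyperbolic surface there is a time-change that is Hölder of every exponent below 1/2 and is not weakly mixing. We also prove that the unit-speed horocycle flow of every closed oriented surface of variable negative curvature has countable Lebesgue spectrum.

## 1. Introduction

Let $h_t$ be an ergodic flow on a probability space $(M,\mu)$. For $f\in L^1(\mu)$ put
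$$T_f(x,t)=\int_0^t f(h_ux)\,du .$$
If $\tau\in L^1(\mu)$ is positive, the *time-change* $h^\tau$ is defined by $h^\tau_{T_\tau(x,t)}x=h_tx$. It preserves $\tau\mu$. A flow has *countable Lebesgue spectrum* if its Koopman group on functions of mean zero is equivalent to the translation group on $L^2(\mathbb R;\ell^2)$. Such a flow is mixing.

### Previous results

Parasyuk [P] proved that the classical horocycle flow has countable Lebesgue spectrum. Kushnirenko [Ku] proved that its time-changes are mixing if
$$\|X\tau/\tau\|_\infty<1, \tag{K}$$
where $X$ generates the geodesic flow, and asked about their spectrum. Marcus [M2] proved mixing without (K) on compact surfaces, also in variable curvature, assuming one continuous derivative along $X$. Katok and Thouvenot [KT, Conjecture 6.8] conjectured that all sufficiently smooth time-changes of horocycle flows have countable Lebesgue spectrum. The following was known.

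* **Compact hyperbolic surfaces.** Forni and Ulcigrai [FU] proved that the maximal spectral type is Lebesgue when $\tau$ has Sobolev regularity greater than $11/2$. Tiedra de Aldecoa proved absolute continuity for $\tau\in C^3$ [T2], and then for regularity slightly below $C^2$ [T3]. Fayad, Forni and Kanigowski [FFK] proved infinite multiplicity for smooth $\tau$, which settled the conjecture for these surfaces. Ravotti [R3], continuing [R1], found the sharp mixing rates for smooth $\tau$.
* **Non-compact surfaces and general unipotent flows.** Absolute continuity was known for smooth $\tau$ under (K) or under unique ergodicity [T1, S]. In the uniquely ergodic case the maximal spectral type is Lebesgue [S]. Simonelli [S] states the removal of (K) in the non-compact case as an open problem. Without (K), polynomial mixing was known under a spectral gap assumption [R2].
* **Variable curvature.** The spectral problem is raised in [T2]. The result of [T3] requires the Margulis parametrization to be a $C^1$ reparametrization of the flow. In general the invariant measures of the two flows are not even equivalent.

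### New results

Let $G$ be a connected semisimple Lie group and $\Gamma$ a lattice. Give $\Gamma\backslash G$ its Haar probability measure and the distance $d$ induced by a left-invariant Riemannian metric. Call $\tau$ *$\alpha$-Hölder* if $|\tau(x)-\tau(y)|\le C\,d(x,y)^\alpha$ whenever $d(x,y)\le1$.

**Theorem 1.** *Let $h_tx=x\exp(tU)$ be an ergodic flow on $\Gamma\backslash G$, with $U\neq0$ ad-nilpotent. If $\tau\in L^2$ is positive and $\alpha$-Hölder for some $\alpha>1/2$, then $h^\tau$ has countable Lebesgue spectrum.*

No compactness, unique ergodicity, spectral gap or smallness is assumed. The theorem is new for smooth time-changes on the modular surface. To my knowledge, even mixing was not known for general Hölder time-changes with $\alpha<1$ on compact surfaces.

**Theorem 2.** *Let $\Gamma$ be any cocompact lattice in $\mathrm{SL}_2(\mathbb R)$, and let $h$ be the horocycle flow. There is a positive function $\tau$, $\alpha$-Hölder for every $\alpha<1/2$, such that $h^\tau$ has a non-constant eigenfunction. For any given $\alpha<1/2$, it can be taken arbitrarily close to $1$ in $C^\alpha$.*

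I do not settle the case of Hölder exponent exactly $1/2$.

**Theorem 3.** *Let $S$ be a closed connected oriented surface with a smooth metric of negative curvature. The unit-speed horocycle flow on $T^1S$ has countable Lebesgue spectrum with respect to its unique invariant probability measure. The same holds if the speed is any positive $C^2$ function.*

Theorems 1 and 3 follow from two abstract statements. An *affine pair* consists of two measure-preserving Borel flows $h,g$ on a standard probability space $(M,\mu)$ with $L^2(\mu)\ne\mathbb C$, such that $h$ is ergodic and
$$g_s\circ h_t=h_{e^{-s}t}\circ g_s. \tag{1}$$

**Theorem 4.** *Let $(h,g)$ be an affine pair. Let $\tau\in L^1$ be positive, and suppose that for some $\eta>0$*
$$\|\tau\circ g_s-2\tau+\tau\circ g_{-s}\|_1\le C|s|^{1+\eta}\qquad(|s|\le1). \tag{2}$$
*Then $h^\tau$ has countable Lebesgue spectrum.*

Put
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},$$
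with generators $U,X,V$. We use the same letters in the universal cover of $\mathrm{SL}_2(\mathbb R)$.

**Theorem 5.** *Let $\mathrm{SL}_2(\mathbb R)$, or its universal cover, act on the right on a non-trivial standard probability space, preserving the measure. Suppose $h_tx=xu_t$ is ergodic. Let $\tau\in L^2$ be positive, and suppose that for some $\alpha>1/2$ and $\beta>0$*
$$\|\tau(\cdot\,v_r)-\tau\|_2\le C|r|^\alpha,\qquad \|\tau(\cdot\,a_s)-\tau\|_2\le C|s|^\beta. \tag{3}$$
*Then $h^\tau$ has countable Lebesgue spectrum.*

Theorem 5 also covers the Teichmüller horocycle flow, for any ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure on a stratum of translation surfaces.

### Method

The main step (§3) shows that **condition (K) can always be achieved by a measurable conjugacy**, with an arbitrarily small constant. It is a version, with control of derivatives along $g$, of the classical fact that an integrable function is cohomologous to a nearly constant one (see [Ko]). The spectral problem then becomes perturbative, and Mourre's differential inequality [Mo] gives both the type and the multiplicity (§4).

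In §5 we show that a function satisfying (3) is cohomologous to one satisfying (2). The proof uses the opposite horocycle flow to undo the shearing of transverse arcs. This idea was suggested by the key geometric lemma of [R1]. Theorems 3 and 2 are proved in §6 and §7.

Inner products are linear in the first variable. Constants $C$ may change from line to line.

## 2. Coboundaries

In §§2–4, $(h,g)$ is an affine pair. Write $D_sf=f\circ g_s$, and let $X$ be the generator of $D_s$.

For $f\in L^1$ and $b$ measurable, write $f=\partial b$ if for every $t$
$$T_f(x,t)=b(h_tx)-b(x)\quad\text{for a.e. }x.$$
Such an $f$ is a *coboundary*. Two functions are *cohomologous* if they differ by a coboundary.

We may assume that the identity holds for all $t$ on an invariant conull set. Indeed, by Fubini's theorem, $t\mapsto b(h_tx)-T_f(x,t)$ is a.e. constant for $x$ in an invariant conull set, and we can redefine $b(x)$ to be that constant.

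We use the following elementary facts.

* Coboundaries have mean zero, by the ergodic theorem.
* For $f\in L^1$ we have $f\circ h_t-f=\partial\, T_f(\cdot,t)$.
* If $f=\partial b$, then $D_sf=\partial(e^sD_sb)$, by (1).
* If $f_n=\partial b_n$, $f_n\to f$ in $L^1$ and $b_n\to b$ in measure, then $f=\partial b$.

We also recall a standard lemma.

**Lemma 6.** *If $\tau,\tau'\in L^1$ are positive and cohomologous, then $h^\tau$ and $h^{\tau'}$ are isomorphic.*

*Proof.* Let $\tau-\tau'=\partial b$ and $\Psi(x)=h^{\tau'}_{b(x)}x$. Then
$$\Psi(h_tx)=h^{\tau'}_{b(h_tx)+T_{\tau'}(x,t)}x=h^{\tau'}_{T_\tau(x,t)}\Psi(x).$$
So $\Psi$ intertwines the two flows. Its inverse is $x\mapsto h^\tau_{-b(x)}x$.

For bounded $F$, the time average of $F\circ\Psi$ along $h^\tau$ at $x$ equals that of $F$ along $h^{\tau'}$ at $\Psi(x)$. The points $\Psi(x)$ and $x$ lie on the same orbit. The ergodic theorem therefore gives $\int (F\circ\Psi)\,\tau\,d\mu=\int F\tau'\,d\mu$. ∎

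## 3. A normal form

For $0<\kappa<1$, let $\mathcal C^{1+\kappa}$ be the Banach space of real functions $p$ such that $s\mapsto D_sp$ is a $C^1$ map into $L^\infty$ and
$$\|p\|_{\mathcal C^{1+\kappa}}=\|p\|_\infty+\|Xp\|_\infty+\sup_{0<|s|\le1}|s|^{-\kappa}\|D_sXp-Xp\|_\infty<\infty .$$

**Proposition 7.** *Let $\tau\in L^1$ be real, not necessarily positive, with mean $1$. Suppose (2) holds with $0<\eta<1$, and put $\kappa=\eta/3$. Then for every $\delta>0$, $\tau$ is cohomologous to a function $1+p$ with $\|p\|_{\mathcal C^{1+\kappa}}<\delta$.*

Fix an even function $k\ge0$ in $C_c^\infty(-\frac14,\frac14)$ with integral $1$. For $j\ge0$ set
$$S_jf=\int 2^jk(2^js)\,D_sf\,ds .$$
Since $\|X^mS_jf\|_\infty\le C2^{jm}\|f\|_\infty$ for $m=0,1,2$, we have
$$\|S_jf\|_{\mathcal C^{1+\kappa}}\le C2^{j(1+\kappa)}\|f\|_\infty. \tag{4}$$
Put $C_0=2\|k\|_\infty$. The next lemma is a Calderón–Zygmund decomposition along $h$ that is compatible with smoothing along $g$.

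**Lemma 8.** *Let $\theta\in L^1$ be real, $\lambda>C_0\|\theta\|_1$, $j\ge1$, and $i,i'\in\{j-1,j\}$. Then there are $p$ and $b$ with*
$$S_iS_{i'}\theta=S_ip+\partial b,\qquad \|p\|_\infty\le\lambda,\qquad \mu(b\ne0)\le C_0\|\theta\|_1/\lambda .$$

*Proof.* For $F\ge0$ with $\int F\,d\mu<\lambda$, define
$$W_F(x)=\sup_{t\ge0}\,\big(T_F(x,t)-\lambda t\big)\ \ge 0.$$
By the ergodic theorem, $W_F$ is finite on an invariant conull set. By the maximal ergodic theorem,
$$\mu(W_F>0)\le\|F\|_1/\lambda. \tag{5}$$
The map $F\mapsto W_F$ is monotone, and (1) gives
$$e^sD_sW_F=W_{D_sF}. \tag{6}$$

For $t\ge0$, splitting the supremum at time $t$ gives
$$T_F(x,t)-\lambda t+W_F(h_tx)\ \le\ W_F(x)\ \le\ T_F(x,t)+W_F(h_tx).$$
So the cocycle $c(x,t)=T_F(x,t)+W_F(h_tx)-W_F(x)$ satisfies $0\le c(x,t)\le\lambda t$. It is therefore Lipschitz in $t$, and equals $T_{p_F}(x,t)$ with $p_F(x)=\limsup_n n\,c(x,1/n)$. Thus
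$$F=p_F-\partial W_F,\qquad 0\le p_F\le\lambda. \tag{7}$$

Now let $\vartheta=S_{i'}\theta$ and
$$\Theta=2^j\|k\|_\infty\int_{|s|\le2^{-j}}D_s|\theta|\,ds .$$
Then $\|\Theta\|_1=C_0\|\theta\|_1<\lambda$, and $|D_s\vartheta|\le\Theta$ for $|s|\le2^{-j-1}$. Apply (7) to the positive and negative parts of $\vartheta$. We get $\vartheta=p+\partial w$, where $|p|\le\lambda$ and $w=W_{\vartheta^-}-W_{\vartheta^+}$.

By (6) and monotonicity, $|e^sD_sw|\le W_\Theta$ for $|s|\le2^{-j-1}$. Hence
$$b=\int 2^ik(2^is)\,e^sD_sw\,ds$$
converges absolutely almost everywhere, and $|b|\le W_\Theta$. Integrating the identity $D_s\vartheta=D_sp+\partial(e^sD_sw)$ gives $S_i\vartheta=S_ip+\partial b$. The bound on $\mu(b\neq0)$ follows from (5) applied to $\Theta$. ∎

*Proof of Proposition 7.* Let $f=\tau-1$. Since $k$ is even, (2) gives $\|S_jf-f\|_1\le C2^{-j(1+3\kappa)}$. The functions $\theta_j=(S_j-S_{j-1})f$ satisfy a bound of the same form. The operators $S_j$ commute, so for every $J$ we have, in $L^1$,
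$$f=S_J^3f+\sum_{j>J}\big(S_j^2+S_jS_{j-1}+S_{j-1}^2\big)\theta_j. \tag{8}$$

If $J$ is large, Lemma 8 applies with $\lambda=2^{-j(1+2\kappa)}$ to each of the three terms of index $j>J$. By (4), the $j$-th summand of (8) equals $p_j+\partial b_j$, where
$$\|p_j\|_{\mathcal C^{1+\kappa}}\le C2^{-j\kappa},\qquad \mu(b_j\ne0)\le C2^{-j\kappa}.$$
By the Borel–Cantelli lemma, $\sum b_j$ converges almost everywhere. So the series in (8) is cohomologous to $\sum_{j>J}p_j$. Fix $J$ so large that this sum has norm less than $\delta/2$.

It remains to treat $S_J^3f$. Let
$$\theta=\frac1R\int_0^R(S_Jf)\circ h_t\,dt .$$
Then $\theta-S_Jf=\partial b$ with $b\in L^1$, so $S_J^3f$ is cohomologous to $S_J^2\theta$. Choose $\lambda>0$ with $C2^{J(1+\kappa)}\lambda<\delta/2$, where $C$ is the constant in (4). By ergodicity, $C_0\|\theta\|_1<\lambda$ for large $R$. Lemma 8 then shows that $S_J^2\theta$ is cohomologous to a function of $\mathcal C^{1+\kappa}$-norm less than $\delta/2$. ∎

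## 4. Proof of Theorem 4

Let $H_0$ be the self-adjoint operator on $L^2(\mu)$ with $e^{itH_0}f=f\circ h_t$. By (1),
$$D_sH_0D_{-s}=e^sH_0. \tag{9}$$

### 4.1. The unperturbed flow

The kernel of $H_0$ consists of the constants. Complex conjugation exchanges the positive and negative spectral subspaces $\mathcal H_\pm$ of $H_0$. We use the Gelfand–Naimark classification of unitary representations of the affine group (see [F, Chapter 6]). It provides a Hilbert space $\mathcal K\neq0$ and an identification
$$\mathcal H_+=L^2((0,\infty),d\lambda;\mathcal K),\qquad H_0F(\lambda)=\lambda F(\lambda),\qquad D_sF(\lambda)=e^{s/2}F(e^s\lambda). \tag{10}$$

**Lemma 9.** *The space $\mathcal K$ is infinite-dimensional.*

*Proof.* The pair $(h,g)$ defines an action of the group $P$ of orientation-preserving affine maps of the line. The flow $h$ corresponds to the subgroup $N$ of translations.

We first show that every $P$-orbit is null. Otherwise, by ergodicity, we may assume that $M=P/Q$ for a closed subgroup $Q$. If $Q\subset N$, then $M$ maps equivariantly onto $P/N\cong\mathbb R$, which has no invariant probability measure. So $Q$ contains a non-trivial dilation. If $Q$ also contains a non-trivial translation, then $Q\supset N$ and $h$ acts trivially, which is excluded. In the remaining case $Q$ is abelian and fixes the centre of the dilation. Then $M$ maps equivariantly onto the line, which again has no invariant probability measure.

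It follows that the orbit equivalence relation is $\mu\times\mu$-null.

Take non-zero real functions $w,k\in C_c^\infty(\mathbb R)$ with $\int w=0$, and put
$$B=\iint w(t)k(s)\,e^{itH_0}D_s\,dt\,ds .$$
In the model (10), $B$ has the kernel
$$\hat w(\lambda)\,k(\log(\lambda'/\lambda))\,(\lambda\lambda')^{-1/2}\,\mathrm{Id}_{\mathcal K},\qquad \hat w(\lambda)=\int w(t)e^{it\lambda}dt.$$
The scalar factor is non-zero. It is square integrable because $\hat w(0)=0$.

If $\dim\mathcal K<\infty$, then $B$ is a non-zero Hilbert–Schmidt operator on $L^2(\mu)$. The signed measure on $M\times M$ representing $B$ is then absolutely continuous with respect to $\mu\times\mu$. But by the definition of $B$, this measure is carried by the orbit relation. This is a contradiction. ∎

### 4.2. Stability of spectral densities

Fix $0<\kappa\le1/2$. Let $\tau=1+p$ with $\|p\|_{\mathcal C^{1+\kappa}}\le1/2$.

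The operator $H=\tau^{-1}H_0$, with the domain of $H_0$, is self-adjoint on $L^2(\tau\mu)$. By the chain rule along orbits, the generator of $h^\tau$ extends $H$, and hence equals it. For $\operatorname{Im}z>0$ and $F\in L^2(\mu)$,
$$\big\langle (H-z)^{-1}\tau^{-1}F,\ \tau^{-1}F\big\rangle_{L^2(\tau\mu)}=\big\langle (H_0-z\tau)^{-1}F,\ F\big\rangle_{L^2(\mu)}. \tag{11}$$

**Proposition 10.** *Let $I$ be an open interval with compact closure in $(0,\infty)$, and let $\|F\|_2+\|XF\|_2\le1$. On $I$, the spectral measure of $\tau^{-1}F$ for $H$ has a bounded density $\rho_{p,F}$, and*
$$\|\rho_{p,F}-\rho_{0,F}\|_{L^\infty(I)}\le C\,\|p\|_{\mathcal C^{1+\kappa}}^{\kappa/2}.$$
*The constant depends only on $I$ and $\kappa$.*

*Proof.* If $q\in L^\infty$ and $\operatorname{Im}q\ge c>0$, then $\mathcal R(q)=(H_0-q)^{-1}$ exists and has norm at most $1/c$. We have
$$\operatorname{Im}\langle\mathcal R(q)F,F\rangle=\int\operatorname{Im}q\,|\mathcal R(q)F|^2\,d\mu,$$
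and a similar identity for the adjoint. Hence
$$\|\mathcal R(q)F\|_2^2,\ \ \|\mathcal R(q)^*F\|_2^2\ \le\ c^{-1}|\langle\mathcal R(q)F,F\rangle|. \tag{12}$$

By (9), $\mathcal R(e^{-s}D_sq)=e^sD_s\mathcal R(q)D_{-s}$. Suppose $s\mapsto D_sq$ is differentiable in $L^\infty$. Differentiating at $s=0$, with $\mathcal R=\mathcal R(q)$, gives
$$\langle\mathcal R\,(Xq-q)\,\mathcal RF,F\rangle=\langle\mathcal RF,F\rangle-\langle\mathcal RXF,F\rangle-\langle\mathcal RF,XF\rangle. \tag{13}$$

Let $\sigma=\tau-X\tau$. Then $\frac12\le\sigma\le\frac32$, and $\|D_s\sigma-\sigma\|_\infty\le|s|^\kappa$ for $|s|\le1$. Fix $z=\lambda+i\nu$ with $\lambda\in I$ and $0<\nu\le1$. For $0\le\varepsilon\le1$ define
$$q_\varepsilon=z\Big(\tau+i\int_0^\varepsilon D_s\sigma\,ds\Big),\qquad \mathcal R_\varepsilon=\mathcal R(q_\varepsilon),\qquad \Phi_p(\varepsilon)=\langle\mathcal R_\varepsilon F,F\rangle .$$
Since $\operatorname{Im}q_\varepsilon\ge(\nu+\lambda\varepsilon)/2$, the function $\Phi_p$ is $C^1$ on $[0,1]$. Its derivative is
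$$\Phi_p'(\varepsilon)=\langle\mathcal R_\varepsilon\, q_\varepsilon'\,\mathcal R_\varepsilon F,F\rangle,\qquad q_\varepsilon'=izD_\varepsilon\sigma .$$
Using $Xq_\varepsilon=z\big(X\tau+i(D_\varepsilon\sigma-\sigma)\big)$, we find
$$q'_\varepsilon-i(q_\varepsilon-Xq_\varepsilon)=z\Big((i-1)(D_\varepsilon\sigma-\sigma)+\int_0^\varepsilon D_s\sigma\,ds\Big).$$
The right side has $L^\infty$ norm at most $C\varepsilon^\kappa$. So (12) and (13) give
$$|\Phi_p'|\le|\Phi_p|+C\varepsilon^{-1/2}|\Phi_p|^{1/2}+C\varepsilon^{\kappa-1}|\Phi_p|\le C\varepsilon^{\kappa-1}(1+|\Phi_p|).$$
Also $|\Phi_p(1)|\le2/\lambda$. Gronwall's inequality now yields, uniformly in $z$, $p$ and $F$,
$$|\Phi_p(\varepsilon)|\le C,\qquad |\Phi_p(\varepsilon)-\Phi_p(0)|\le C\varepsilon^\kappa. \tag{14}$$

By (11), $\pi^{-1}\operatorname{Im}\Phi_p(0)$ is the Poisson integral at $z$ of the spectral measure of $\tau^{-1}F$. It is bounded, so on $I$ this measure has a bounded density. The density is the a.e. limit of $\pi^{-1}\operatorname{Im}\Phi_p(0)$ as $\nu\to0$.

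Finally let $\delta=\|p\|_{\mathcal C^{1+\kappa}}>0$. The functions $q_\varepsilon$ associated with $p$ and with $0$ differ by at most $C\delta$. The resolvent identity, (12) and (14) give $|\Phi_p(\varepsilon)-\Phi_0(\varepsilon)|\le C\delta/\varepsilon$. Hence
$$|\Phi_p(0)-\Phi_0(0)|\le C(\varepsilon^\kappa+\delta/\varepsilon).$$
Take $\varepsilon=\delta^{1/2}$ and let $\nu\to0$. ∎

### 4.3. Conclusion

Let $\tau$ be as in Theorem 4. We may assume that $\int\tau\,d\mu=1$ and $\eta<1$. By Proposition 7 and Lemma 6, for every $\delta\in(0,\frac12)$ the flow $h^\tau$ is isomorphic to some $h^{1+p}$ with $\|p\|_{\mathcal C^{1+\kappa}}<\delta$. Here $\kappa=\eta/3$ does not depend on $\delta$.

The domain of $X$ is dense. So Proposition 10 shows that the spectrum is absolutely continuous on $(0,\infty)$.

Fix $I$ as in Proposition 10, and fix $n\ge1$. Choose $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $I$. By Lemma 9 there are orthonormal vectors $e_1,\dots,e_n\in\mathcal K$. For $c\in\mathbb C^n$ let
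$$F_c(\lambda)=\chi(\lambda)\sum_i c_ie_i$$
in the model (10). Then $\|F_c\|_2+\|XF_c\|_2\le C|c|$, and $\rho_{0,F_c}=|c|^2$ on $I$. If $\delta$ is small enough, Proposition 10 gives $\rho_{p,F_c}\ge|c|^2/2$ a.e. on $I$.

Apply this to a countable dense set of $c$. It shows that the matrix of mutual spectral densities of the $n$ vectors $(1+p)^{-1}(\chi e_i)$ has rank $n$ a.e. on $I$. So the spectral multiplicity of $h^\tau$ is at least $n$ at Lebesgue-almost every point of $I$.

Since $I$ and $n$ are arbitrary, the spectrum on $(0,\infty)$ is Lebesgue of infinite multiplicity. Complex conjugation gives the same on $(-\infty,0)$. By ergodicity, the eigenvalue $0$ comes only from the constants. ∎

## 5. Proof of Theorems 5 and 1

In the setting of Theorem 5, put $g_sx=xa_s$. Then $(h,g)$ is an affine pair. Write $\pi(\gamma)f(x)=f(x\gamma)$ and $\pi(a_s)=e^{isA}$. In this section $\|\cdot\|$ is the $L^2$ norm.

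For $t\ne0$, matrix multiplication gives
$$a_{-s}\,u_t\,a_{-s}=v_{(e^{s}-1)/t}\;u_t\;v_{(e^{-s}-1)/t}. \tag{15}$$
By continuity in $s$, this also holds in the universal cover. It says that, up to small displacements along $V$, the map $h_t$ reverses the direction of short geodesic arcs. We deduce that a function whose $A$-frequencies all have the same sign is nearly orthogonal to its translates.

**Lemma 11.** *Let $\psi$ be smooth and supported in $\{\frac12\le|y|\le2\}$. Let $K\ge1$ and $L\ge2$. Suppose that $\|\zeta\|\le m$ and $\|\pi(v_r)\zeta-\zeta\|\le mK|r|$ for all $r$. Then $\xi=\psi(A/L)\zeta$ satisfies*
$$\sup_{0\le R\le L}\|T_\xi(\cdot,R)\|\le C_\psi\,m\sqrt{K\log L}.$$

*Proof.* Splitting $\psi$ in two, we may assume that it is supported on one side of $0$. Write $\psi(y/L)=\int k_L(s)e^{isy}ds$, where $k_L(s)=Lk_1(Ls)$ and $k_1$ is a Schwartz function. Since $\psi(y)\overline{\psi(-y)}=0$, we have $k_L*\overline{k_L}=0$. Now
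$$c(t):=\langle\pi(u_t)\xi,\xi\rangle=\iint k_L(s')\,\overline{k_L(s)}\,\langle\pi(a_{-s}u_ta_{s'})\zeta,\zeta\rangle\,ds\,ds' .$$

Let $|s|,|s'|\le1$. By (15) and the relation $v_ra_\sigma=a_\sigma v_{e^\sigma r}$,
$$a_{-s}u_ta_{s'}=v_r\,u_t\,a_{s+s'}\,v_{r'}\qquad\text{with }|r|,|r'|\le C|s/t| .$$
Therefore
$$\big|\langle\pi(a_{-s}u_ta_{s'})\zeta,\zeta\rangle-\langle\pi(u_ta_{s+s'})\zeta,\zeta\rangle\big|\le Cm^2K|s/t| .$$
The second inner product depends only on $s+s'$. Its integral over $\mathbb R^2$ against $k_L(s')\overline{k_L(s)}$ is therefore zero. The region $\max(|s|,|s'|)>1$ contributes $O(m^2L^{-2})$ to either integral.

It follows that $|c(t)|\le Cm^2K/(L|t|)$ for $0<|t|\le L$. Also $|c(t)|\le Cm^2$. For $R\le L$ we conclude that
$$\|T_\xi(\cdot,R)\|^2\le2L\int_0^L|c(t)|\,dt\le Cm^2\Big(1+K\int_{1/L}^L\frac{dt}t\Big)\le Cm^2K\log L .\qquad ∎$$

**Lemma 12.** *If $\tau$ satisfies (3), there is $\eta\in(0,1)$ such that, for every $\psi$ as in Lemma 11 and every $L\ge2$,*
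$$\sup_{0\le R\le L}\|T_{\psi(A/L)\tau}(\cdot,R)\|\le C_{\psi,\tau}\, L^{-\eta}. \tag{16}$$

*Proof.* Fix $\gamma$ with $\frac12<\gamma<\min(\alpha,1)$, and let $\theta=\pi(a_{1/L})\tau-\tau$. By (3),
$$\|\theta\|\le CL^{-\beta},\qquad \|\pi(v_r)\theta-\theta\|\le C\min(|r|^\alpha,L^{-\beta}).$$
So $\|\theta\|\le m$ and $\|\pi(v_r)\theta-\theta\|\le m|r|^\gamma$, with $m=CL^{-\beta(1-\gamma/\alpha)}$.

For $j\geq0$ let $\theta_j=2^j\int_0^{2^{-j}}\pi(v_r)\theta\,dr$. Then $\|\theta_j-\theta\|\le m2^{-j\gamma}$ and $\|V\theta_j\|\le m2^{j(1-\gamma)}$. Put $\zeta_0=\theta_0$ and $\zeta_j=\theta_j-\theta_{j-1}$, so that $\theta=\sum_j\zeta_j$. The function $\zeta_j$ satisfies the hypotheses of Lemma 11 with $3m2^{-j\gamma}$ in place of $m$, and with $K=2^j$.

We have $\psi(A/L)\tau=\tilde\psi(A/L)\theta$, where $\tilde\psi(y)=\psi(y)/(e^{iy}-1)$ is smooth with the same support as $\psi$. So the left side of (16) is at most
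$$Cm\sqrt{\log L}\,\sum_{j\ge0}2^{j(1/2-\gamma)} .$$
The series converges because $\gamma>1/2$. Any $\eta\in(0,1)$ with $\eta<\beta(1-\gamma/\alpha)$ works. ∎

*Proof of Theorem 5.* Choose real even functions $\chi\in C_c^\infty(\mathbb R)$ and $\psi$ as in Lemma 11 with
$$\chi(y)+\sum_L\psi(y/L)=1,$$
where $L$ runs over $2,4,8,\dots$. Put $\tau_L=\psi(A/L)\tau$, which is real. For $w\in C_c^\infty(0,1)$ define
$$E^L_wf=\int w(t)\,\pi(u_{Lt})f\,dt=-\frac1L\int w'(t)\,T_f(\cdot,Lt)\,dt .$$
By (16), for every such $w$ and every $\psi_1$ as in Lemma 11,
$$\|E_w^L\,\psi_1(A/L)\tau\|\le C_{w,\psi_1}L^{-1-\eta}. \tag{17}$$

From $a_su_t=u_{e^st}a_s$ we get
$$XE^L_w=E^L_wX+E^L_{w^\sharp},\qquad w^\sharp=-(tw)' .$$
Also $X\psi(A/L)=L\psi^\flat(A/L)$, where $\psi^\flat(y)=iy\psi(y)$. Applying these rules twice and using (17) gives $\|X^2E_w^L\tau_L\|\le CL^{1-\eta}$. Hence
$$\|(D_s-2+D_{-s})E_w^L\tau_L\|\le C\min(L^{-1-\eta},\,s^2L^{1-\eta}).$$
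The sum of the right side over dyadic $L$ is $O(|s|^{1+\eta})$.

Fix a real $w$ with $\int w=1$, and put
$$\tilde\tau=\chi(A)\tau+\sum_LE_w^L\tau_L .$$
The vector $\chi(A)\tau$ is smooth for $X$, so $\tilde\tau$ satisfies (2). Moreover
$$E^L_w\tau_L-\tau_L=\partial b_L,\qquad b_L=\int w(t)\,T_{\tau_L}(\cdot,Lt)\,dt .$$
By (16), $\|b_L\|\le CL^{-\eta}$. So $\sum b_L$ converges in $L^2$, and $\tilde\tau$ is cohomologous to $\tau$.

Normalize $\int\tau\,d\mu=1$. Proposition 7 does not require positivity, so it applies to $\tilde\tau$. Thus $\tau$ is cohomologous to functions $1+p$ with $\|p\|_{\mathcal C^{1+\eta/3}}$ arbitrarily small. The argument of §4.3 finishes the proof. ∎

*Proof of Theorem 1.* By the Jacobson–Morozov theorem, $U$ belongs to an $\mathfrak{sl}_2$-triple. So $h$ is the $u_t$-flow of a right action of the universal cover of $\mathrm{SL}_2(\mathbb R)$ on $\Gamma\backslash G$. Since $d(x,x\exp Y)\le|Y|$, the Hölder condition implies (3). Now apply Theorem 5. ∎

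## 6. Proof of Theorem 3

Let $\phi$ be the flow along stable horocycles whose base point moves with speed $1/\sigma$, where $\sigma>0$ is a $C^2$ function on $T^1S$.

We use two facts from Marcus [M1]. First, every continuous parametrization of the horocycle foliation is uniquely ergodic. Second, there is a continuous parametrization $h$, the Margulis parametrization, that satisfies (1) with $g$ a constant rescaling of the geodesic flow. The $h$-invariant probability measure $\mu$ is $g$-invariant by uniqueness. So $(h,g)$ is an affine pair. We orient $h$ like $\phi$.

Define $T$ by $h_tx=\phi_{T(x,t)}x$. Thus $T(x,t)$ is the integral of $\sigma$ with respect to arc length along the horocycle from $x$ to $h_tx$. It is a continuous cocycle, strictly increasing in $t$. It need not be absolutely continuous in $t$, so we smooth it.

Take $w\ge0$ in $C_c^\infty(\mathbb R)$ with integral $1$, and set
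$$\tau(x)=\int w(u)\,d_uT(x,u)=-\int w'(u)\,T(x,u)\,du,\qquad b(x)=\int w(u)\,T(x,u)\,du .$$
Both functions are continuous, and $\tau>0$. By the cocycle identity,
$$b(h_tx)+T(x,t)=\int w(u-t)\,T(x,u)\,du .$$
The $t$-derivative of the right side is $\tau(h_tx)$. Hence
$$T_\tau(x,t)=T(x,t)+b(h_tx)-b(x).$$
As in Lemma 6, the homeomorphism $x\mapsto h^\tau_{-b(x)}x$ conjugates $\phi$ to $h^\tau$. By unique ergodicity it carries the invariant measure of $\phi$ to the normalization of $\tau\mu$.

It remains to check (2). Let $j_s(y)$ be the factor by which $g_s$ multiplies horocyclic arc length at $y$. As a function of $s$, it is the stable Jacobi field along the geodesic of $y$, normalized by $j_0(y)=1$. By the Jacobi equation, its first two $s$-derivatives are bounded uniformly for $y\in T^1S$ and $|s|\le1$. By (1),
$$\tau(g_sx)=\int w(e^{-s}u)\,j_s(h_ux)\,\frac{\sigma(g_sh_ux)}{\sigma(h_ux)}\,d_uT(x,u).$$
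So $s\mapsto\tau(g_sx)$ has a uniformly bounded second derivative on $[-1,1]$. Theorem 4 applies. ∎

## 7. Proof of Theorem 2

We construct nested cross-sections and correct $\tau$ repeatedly, so that the return times to these sections become nearly integers. Here $M=\Gamma\backslash\mathrm{SL}_2(\mathbb R)$ is compact, $h_tx=xu_t$ and $g_sx=xa_s$. We write $\operatorname{Var}$ for the total variation of a function on $\mathbb R^2$, and use standard facts about it from [AFP, Chapter 3].

### 7.1. The sections

After conjugating $\Gamma$, we may assume that $a_\ell\in\Gamma$ for some $\ell>0$. Put
$$\iota(y)=\begin{pmatrix}y_1&0\\y_2&1/y_1\end{pmatrix},\qquad \Xi(y,t)=\Gamma\iota(y)u_t,\qquad Q=\{|y_1-1|<\rho,\ |y_2|<\rho\}.$$
Fix $\rho<1/2$ so small that $\Xi$ embeds a neighbourhood of $\overline Q\times[-\rho,\rho]$. In these coordinates $\mu$ is a constant multiple of $dy\,dt$. Constants below depend only on $\Gamma$ and $\rho$.

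Let $\Sigma=\Xi(Q,0)$. The flow $h$ is minimal [H]. So every orbit meets $\Sigma$, and the first return time satisfies $\rho\le r(y)\le C$. The first return map preserves $dy$.

**Lemma 13.** *For smooth $f$, let $F_f(y)=\int_0^{r(y)}f(\Xi(y,t))\,dt$ on $Q$, and let $F_f=0$ outside $Q$. Then*
$$\operatorname{Var}F_f\le C\big(\|f\|_\infty+\|Xf\|_1+\|Vf\|_1\big).$$

*Proof.* A return to $\Sigma$ is a solution of $\iota(y)u_t=\gamma\iota(y')$ with $\gamma\in\Gamma$ and $y'\in Q$. This equation is equivalent to
$$y=\gamma y',\qquad t=t_\gamma(y):=\frac{\gamma_{12}}{y_1y_1'} .$$
Only finitely many $\gamma$ occur with $0\le t\le\sup r$. The lines containing the sides of the corresponding parallelograms $\gamma Q$ cut $Q$ into finitely many convex polygons.

On each polygon, those $t_\gamma$ that are defined there take pairwise distinct values at every point, because $\Sigma$ is embedded. They include $t_{\mathrm{id}}=0$. So on each polygon $r$ equals a single $t_\gamma$, and has bounded gradient. The jumps of $F_f$ across the edges contribute at most $C\|f\|_\infty$ to the variation.

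Inside a polygon,
$$\partial_{y_i}(f\circ\Xi)=c_1\,(Vf)\circ\Xi+c_2\,(Xf)\circ\Xi+c_3\,\partial_t(f\circ\Xi),$$
where the $c_k$ are fixed smooth functions on $\overline Q\times\mathbb R$. Integrating the last term by parts in $t$ gives
$$|\nabla F_f(y)|\le C\|f\|_\infty+C\int_0^{r(y)}\big(|Xf|+|Vf|\big)(\Xi(y,t))\,dt .$$
Integrate over $Q$. The region $\{y\in Q,\ 0\le t<r(y)\}$ parametrizes $M$ exactly once, so the lemma follows. ∎

For $R\in e^{\ell\mathbb N}$ let $\Sigma_R=g_{-\log R}\Sigma$. Since $a_{\log R}\in\Gamma$,
$$g_{-\log R}\,\Xi(y,0)=\Xi\big((y_1,y_2/R),0\big).$$
So the sections $\Sigma_R$ decrease as $R$ increases. We parametrize $\Sigma_R$ by $y\in Q$ through this formula. By (1), its return time is $R\,r(y)$, and its return map is that of $\Sigma$.

Write $\hat f=f\circ g_{-\log R}$. The integral of $f$ over one return to $\Sigma_R$ is $F^R_f:=R\,F_{\hat f}$. Define
$$N_R(f)=\|f\|_\infty+\|Xf\|_1+R^{-1}\|Vf\|_1 .$$
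Then $N_R(f)=N_1(\hat f)$, and Lemma 13 gives
$$\operatorname{Var}F_f^R\le CR\,N_R(f). \tag{18}$$

### 7.2. One correction

**Lemma 14.** *Let $R\in e^{\ell\mathbb N}$ and $1/R\le\varepsilon\le1$. Let $\tau\ge1$ be smooth, and put $N=N_R(\tau)$. There is a smooth $f\ge0$ such that:*

1. *$\|f\|_\infty\le C/(R\varepsilon)$, $\ \|f\|_{C^1}\le CRN\varepsilon^{-2}$, and $N_R(f)\le CN$;*
2. *$f$ is supported in $\{h_tx:\ x\in\Sigma_R,\ 0\le t<\rho\varepsilon R\}$, a set of measure at most $C\varepsilon$;*
3. *$\int_Q\operatorname{dist}\big(F^R_{\tau+f}(y),\mathbb Z\big)\,dy\le C\varepsilon$.*

*Proof.* Let $F=F_\tau^R$. By the coarea formula,
$$\int_0^1\operatorname{Var}\lceil F+c\rceil\,dc\le\int_0^1\sum_{n\ge0}\operatorname{Per}\{F>n-c\}\,dc=\operatorname{Var}F .$$
Choose $c\in(0,1)$ with $\operatorname{Var}\lceil F+c\rceil\le\operatorname{Var}F$.

Let $\omega=\rho\varepsilon/(4RN)$. Let $Q'$ be the square of points of $Q$ at distance more than $2\omega$ from its boundary. Put
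$$m_0=(\lceil F+c\rceil-F)\,1_{Q'} .$$
Then $0\le m_0\le2$, and $F+m_0$ is an integer on $Q'$. By (18), $\operatorname{Var}m_0\le CRN$.

Let $m\in C_c^\infty(Q)$ be the convolution of $m_0$ with a standard mollifier of radius $\omega$. Then $0\le m\le2$, and
$$\|\nabla m\|_1\le CRN,\qquad \|\nabla m\|_\infty\le CRN/\varepsilon,\qquad \|m-m_0\|_1\le\omega\operatorname{Var}m_0\le C\varepsilon .$$

Fix $w\ge0$ in $C_c^\infty(0,\rho)$ with integral $1$. Define $f$ by
$$\hat f(\Xi(y,t))=(R\varepsilon)^{-1}\,m(y)\,w(t/\varepsilon)\quad\text{on }Q\times(0,\rho),$$
and $\hat f=0$ elsewhere. Property 2 is clear. Property 3 follows from $F^R_{\tau+f}=F+m$ and $|Q\setminus Q'|\le C\varepsilon$.

Finally, since $R\varepsilon\ge1$ and $N\ge1$,
$$\|\hat f\|_\infty\le C/(R\varepsilon),\qquad \|\nabla\hat f\|_1\le CN,\qquad \|\nabla\hat f\|_\infty\le CN\varepsilon^{-2}.$$
The map $g_{\log R}$ has Lipschitz constant $O(R)$. This gives property 1. ∎

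### 7.3. The limit

Set
$$R_n=e^{\ell n^2},\qquad \varepsilon_n=2^{-n}R_n/R_{n+1}=2^{-n}e^{-\ell(2n+1)} .$$
Choose $n_0$ so that $R_n\varepsilon_n\ge1$ for $n\ge n_0$. Start with $\tau_{n_0}=1$. Let $\tau_{n+1}=\tau_n+f_n$, where $f_n$ is given by Lemma 14 for $(R_n,\varepsilon_n,\tau_n)$.

The norm $N_R$ decreases with $R$. So $N_{R_{n+1}}(\tau_{n+1})\le(1+C)N_{R_n}(\tau_n)$, and hence $N_{R_n}(\tau_n)\le(1+C)^n$. By interpolation,
$$\|f_n\|_{C^\alpha}\le C\|f_n\|_\infty^{1-\alpha}\|f_n\|_{C^1}^\alpha\le e^{Cn}R_n^{2\alpha-1}=e^{Cn-(1-2\alpha)\ell n^2},$$
with $C$ independent of $n_0$. Therefore $\tau=\lim\tau_n\geq1$ belongs to $C^\alpha$ for every $\alpha<1/2$. Moreover $\|\tau-1\|_{C^\alpha}\to0$ as $n_0\to\infty$.

Let $t_n(x)$ be the first positive time at which the $h$-orbit of $x$ meets $\Sigma_{R_n}$. Define
$$\varphi_n(x)=\exp\big(-2\pi i\,T_{\tau_n}(x,t_n(x))\big).$$
To compare $\varphi_{n+1}$ with $\varphi_n$, split $T_{\tau_{n+1}}(x,t_{n+1}(x))$ at the time $t_n(x)$.

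The first part is $T_{\tau_{n+1}}(x,t_n(x))$. It equals $T_{\tau_n}(x,t_n(x))$ unless $x$ lies in the set of property 2, which has measure at most $C\varepsilon_n$.

Because the sections are nested, the second part is a sum of values of $F^{R_n}_{\tau_{n+1}}$ at consecutive visits to $\Sigma_{R_n}$. There are at most $CR_{n+1}/R_n$ such visits. When $x$ is distributed according to $\mu$, the position of the first visit has a uniformly bounded density on $Q$. The same holds for each later visit, since the return map preserves $dy$. By property 3,
$$\|\varphi_{n+1}-\varphi_n\|_1\le C\varepsilon_n+C\varepsilon_n\frac{R_{n+1}}{R_n}\le C2^{-n}.$$
So $\varphi_n$ converges in $L^1$ to a function $\varphi$ with $|\varphi|=1$.

Fix $t>0$. If $t_n(x)>t$, then
$$\varphi_n(h_tx)=e^{2\pi iT_{\tau_n}(x,t)}\varphi_n(x).$$
The condition $t_n(x)>t$ fails on a set of measure $O(t/R_n)$. Passing to the limit, we get $\varphi(h_tx)=e^{2\pi iT_\tau(x,t)}\varphi(x)$ almost everywhere. As in §2, we can modify $\varphi$ on a null set so that this holds for all $t$ on an invariant conull set. Then
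$$\varphi\circ h^\tau_t=e^{2\pi it}\varphi .$$
This proves Theorem 2. ∎

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[F] G. B. Folland, *A Course in Abstract Harmonic Analysis*, CRC Press, 1995.

[FFK] B. Fayad, G. Forni, A. Kanigowski, Lebesgue spectrum of countable multiplicity for conservative flows on the torus, *J. Amer. Math. Soc.* 34 (2021); arXiv:1609.03757.

[FU] G. Forni, C. Ulcigrai, Time-changes of horocycle flows, *J. Mod. Dyn.* 6 (2012), 251–273.

[H] G. A. Hedlund, Fuchsian groups and transitive horocycles, *Duke Math. J.* 2 (1936), 530–542.

[Ko] A. V. Kochergin, On the homology of functions over dynamical systems, *Dokl. Akad. Nauk SSSR* 231 (1976).

[KT] A. Katok, J.-P. Thouvenot, Spectral properties and combinatorial constructions in ergodic theory, *Handbook of Dynamical Systems*, Vol. 1B, Elsevier, 2006, 649–743.

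[Ku] A. G. Kushnirenko, Spectral properties of certain dynamical systems with polynomial dispersal, *Moscow Univ. Math. Bull.* 29 (1974), 82–87.

[M1] B. Marcus, Unique ergodicity of the horocycle flow: variable negative curvature case, *Israel J. Math.* 21 (1975), 133–144.

[M2] B. Marcus, Ergodic properties of horocycle flows for surfaces of negative curvature, *Ann. of Math.* 105 (1977), 81–105.

[Mo] E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, *Comm. Math. Phys.* 78 (1981), 391–408.

[P] O. S. Parasyuk, Flows of horocycles on surfaces of constant negative curvature, *Uspekhi Mat. Nauk* 8 (1953), no. 3, 125–126.

[R1] D. Ravotti, Quantitative equidistribution of horocycle push-forwards of transverse arcs, *Enseign. Math.* 66 (2020).

[R2] D. Ravotti, Polynomial mixing for time-changes of unipotent flows, arXiv:2011.11213.

[R3] D. Ravotti, Mixing asymptotics for time-changes of horocycle flows, arXiv:2512.01488.

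[S] L. D. Simonelli, Absolutely continuous spectrum for parabolic flows/maps, arXiv:1606.04962.

[T1] R. Tiedra de Aldecoa, Spectral analysis of time changes for horocycle flows, arXiv:1202.4640.

[T2] R. Tiedra de Aldecoa, Commutator methods for the spectral analysis of uniquely ergodic dynamical systems, arXiv:1208.3784.

[T3] R. Tiedra de Aldecoa, Spectral properties of horocycle flows for surfaces of constant negative curvature, arXiv:1506.06388.
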